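\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools,hyperref}
\usepackage[margin=22truemm]{geometry}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cH}{\mathcal H}
\newcommand{\im}{\operatorname{im}}
\newcommand{\one}{\mathbf 1}
\newcommand{\sd}{\mathbin{\triangle}}

\begin{document}

\title{Uniform measure equivalence and direct products for Thompson's group $F$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Thompson's group $F$ is not uniformly measure equivalent to
$F\times\Z$, nor to any other direct product of two infinite finitely generated
groups. This settles the measure-preserving form of a question of Bridson.
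\end{abstract}

\maketitle

\section{Introduction}

Bridson asked whether Thompson's group $F$ is quasi-isometric to $F\times\Z$
(see \cite{Burillo}). By Gromov's criterion \cite{Gromov}, two finitely
generated groups are quasi-isometric exactly when they admit commuting proper
cocompact actions on a locally compact space. If this space carries a nonzero
invariant Radon measure, then the groups are \emph{uniformly measure
equivalent} (see Subsection~\ref{subsec:couplings}). We answer Bridson's
question in this measured setting, as part of the following three results.

\begin{theorem}\label{thm:uniform}
The group $F$ is not uniformly measure equivalent to a direct product of two
infinite finitely generated groups. In particular, it is not uniformly measure
equivalent to $F\times\Z$.
\end{theorem}

\begin{theorem}\label{thm:integrable}
If $\Lambda_1$ and $\Lambda_2$ are finitely generated groups of exponential
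growth, then no measure equivalence coupling of $F$ and
$\Lambda_1\times\Lambda_2$ has an integrable $F$-valued cocycle.
\end{theorem}

\begin{theorem}\label{thm:classification}
For integers $a,b,k,d\geq0$, the groups $F^a\times\Z^k$ and $F^b\times\Z^d$ are
uniformly measure equivalent if and only if $a=b$ and $k=d$.
\end{theorem}

We do not settle Bridson's question for arbitrary quasi-isometries. Our proofs
need the invariant measure (Remark~\ref{rem:limits}).

\subsection*{Quasi-isometries and direct products}
The difficulty in Bridson's question is that $F$ contains undistorted copies of
the groups from which it is to be distinguished. Burillo \cite{Burillo} embedded
$F\times\Z^k$ quasi-isometrically in $F$ for every $k$. Guba and Sapir
\cite{GubaSapir} and Cleary and Taback \cite{ClearyTaback} did the same for
$F^a\times\Z^k$. For $a\geq1$, the groups in Theorem~\ref{thm:classification}
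therefore embed quasi-isometrically in one another, and no invariant that is
monotone under such embeddings can separate them.

Shalom proved that quasi-isometric amenable groups are uniformly measure
equivalent \cite{Shalom}. Had $F$ been amenable, Theorem~\ref{thm:uniform} would
have answered Bridson's question in full. However, OpenAI recently proved that
$F$ is nonamenable \cite{OpenAI}, and quasi-isometric nonamenable groups need
not even be measure equivalent (see \cite{Whyte,FurmanSurvey}). The
nonamenability of $F$ plays no role in our arguments.

\subsection*{Stability and quantitative measure equivalence}
Without a bound on the cocycles, $F$ does absorb direct factors. Jolissaint
showed that its group von Neumann algebra is McDuff \cite{Jolissaint}.
Tucker-Drob showed that $F$ is stable in the sense of Jones and Schmidt, so that
$F$ is measure equivalent to $F\times A$ for every countable amenable group $A$
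\cite{TuckerDrob}. Taking $A=\Z$ and $A=(\Z/2\Z)\wr\Z$ shows that the hypotheses
on the cocycles in all three theorems are needed.

Integrable measure equivalence was introduced by Bader, Furman and Sauer
\cite{BFS}, and finer integrability conditions were studied by Delabie,
Koivisto, Le Ma\^itre and Tessera \cite{DKLMT}. Growth \cite[Appendix~B]{Austin}
and the isoperimetric profile \cite{DKLMT} obstruct the existence of integrable
couplings, but neither distinguishes $F$ from $F\times\Z$. Our obstruction comes
from Farley's action of $F$ on a space with walls \cite{Farley}, which we
describe by charts, as in Hughes' zipper actions \cite{Hughes}.

\subsection*{Outline of the proofs of Theorems~\ref{thm:uniform}
and~\ref{thm:integrable}}
Each element of $F$ determines a family of dyadic parametrisations of
subintervals of $[0,1]$, which we call charts. The word metric is comparable to
the number of charts in which two such families differ. Two charts are
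compatible if they occur together in one family.

Consider a coupling of $F$ with $\Lambda_1\times\Lambda_2$. Both theorems follow
once we know that one of the factors moves sublinearly in $F$
(Proposition~\ref{prop:main}). Suppose that neither does. Each $\Lambda_i$ then
contains a stationary random path of positive speed, along which some charts
appear and never disappear again (Lemma~\ref{lem:path}). These permanent charts
are pairwise compatible, and they do not change when the path is translated by
the commuting factor. The probability $p_1$ that a chart is permanent for the
first path is thus invariant under $\Lambda_2$.

Poincar\'e recurrence in $F$ produces a permanent chart of the first path and a
permanent chart of the second that are incompatible
(Lemma~\ref{lem:invariant}). The second path must then destroy the first chart
for good (Lemma~\ref{lem:two}). This makes $p_1$ a nonzero function on a space
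of \emph{finite} measure on which $\Lambda_1$ acts. Averaging there gives a
nonzero function invariant under both factors, and hence under $F$. But every
chart has infinitely many pairwise incompatible translates, so no such function
exists.

\subsection*{Outline of the proof of Theorem~\ref{thm:classification}}
We apply Proposition~\ref{prop:main} to each copy of $F$ in $F^a\times\Z^k$. A
growth estimate matches these copies bijectively with the copies of $F$ in
$F^b\times\Z^d$. The factor $\Z^d$ is then sublinear in all of them, and its
average displacement gives an injective linear map $\R^d\to\R^k$.

\subsection*{Declaration on the use of AI}
This paper was written by Claude, a large language model from Anthropic. The
proofs have not been refereed or formally verified.

\section{Preliminaries}

Every finitely generated group carries a fixed word length $|\cdot|$, and on a
direct product we use the sum of the word lengths of the factors. A function
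$\ell\colon\Gamma\to[0,\infty)$ on such a group is \emph{sublinear} if
\[
\max\{\ell(\gamma):|\gamma|\leq n\}=o(n).
\]
Measure spaces are standard and $\sigma$-finite. Since all groups are countable,
we discard invariant null sets without further comment.

\subsection{Thompson's group $F$}

We regard $F$ as a group of homeomorphisms of $[0,1]$ and use the following
facts from \cite[Section~4]{CFP}. The group $F$ is torsion-free and has
exponential growth. Every nondegenerate interval supports a nontrivial element
of $F$. Finally, $F$ acts transitively on the nondegenerate closed intervals
with dyadic endpoints in $(0,1)$.

For a standard dyadic interval $I=[j2^{-n},(j+1)2^{-n}]\subseteq[0,1]$, let
$\varphi_I\colon[0,1]\to I$ be the increasing affine bijection, and let $S$ be
the set of all these maps. A \emph{chart} is a map $g\circ\varphi_I$ with
$g\in F$ and $\varphi_I\in S$. The group $F$ acts by composition on the
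countable set $\cP$ of charts. Put
\[
\|g\|=\#(gS\sd S)\qquad(g\in F).
\]

\begin{lemma}\label{lem:metric}
There is $C\geq1$ such that $C^{-1}|g|\leq\|g\|\leq C|g|$ for all $g\in F$.
\end{lemma}

\begin{proof}
We have $g\varphi_I\in S$ exactly when $g$ maps $I$ affinely onto a standard
dyadic interval. The intervals for which this fails are the interior vertices of
the domain tree in the reduced tree diagram of $g$. Hence $\#(gS\setminus S)$ is
the number $N(g)$ of carets of that tree, and $\|g\|=N(g)+N(g^{-1})=2N(g)$. By
\cite{Burillo,BCS}, the function $N$ is comparable to the word length.
\end{proof}

Two charts are \emph{compatible} if both lie in $gS$ for some $g\in F$. This
relation is $F$-invariant.

\begin{lemma}\label{lem:compatible}
Let $\varphi$ and $\psi$ be charts.
\begin{enumerate}[\upshape(a)]
\item If they are compatible and have the same image, then they are equal.
\item If $h\in F\setminus\{1\}$ is supported in $\im\varphi\cap\im\psi$, then
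$\varphi$ and $h\varphi$ are not both compatible with $\psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Standard dyadic intervals are nested or have disjoint interiors. So if $\varphi$
and $\psi$ are compatible and their images have a common interior point, then
one image contains the other, and $\psi^{-1}\varphi$ is affine on its domain.
This gives (a).

In (b), the element $h$ preserves $\im\varphi\cap\im\psi$, and $h\varphi$ has
the same image as $\varphi$. If both charts were compatible with $\psi$, then
$\psi^{-1}\varphi$ and $\psi^{-1}h\varphi$ would be increasing affine maps with
the same domain and range. They would be equal, forcing $h=1$.
\end{proof}

\subsection{Couplings}\label{subsec:couplings}

A \emph{measure equivalence coupling} of countable groups $G$ and $\Lambda$ is a
nonzero measure space $(\Omega,\mu)$ with commuting, free, measure-preserving
actions of $G$ and $\Lambda$, together with fundamental domains $Y$ for $G$ and
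$X$ for $\Lambda$, both of finite measure. We normalise $\mu(Y)=1$. The cocycles
$\beta\colon\Lambda\times Y\to G$ and $\alpha\colon G\times X\to\Lambda$ are
defined by
\[
\lambda\cdot y\coloneqq\beta(\lambda,y)\lambda y\in Y,
\qquad
g\cdot x\coloneqq\alpha(g,x)gx\in X.
\]
These formulas give measure-preserving actions of $\Lambda$ on $Y$ and of $G$ on
$X$.

Let $G$ and $\Lambda$ be finitely generated. The cocycle $\beta$ is
\emph{integrable} if $|\beta(\lambda,\cdot)|\in L^1(Y)$ for every $\lambda$. The
coupling is \emph{uniform} if all the functions $|\beta(\lambda,\cdot)|$ and
$|\alpha(g,\cdot)|$ are essentially bounded, and the groups are then called
\emph{uniformly measure equivalent}. Commuting proper cocompact actions with a
nonzero invariant Radon measure give a uniform coupling: take the product with a
free probability-measure-preserving action of $G\times\Lambda$, and choose
fundamental domains lying over a compact set.

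Every coupling disintegrates into couplings on which $G\times\Lambda$ acts
ergodically \cite[Lemma~2.2]{Furman}. Almost every component inherits
integrability or uniformity. From now on, all couplings are ergodic.

For $y\in Y$, let $\kappa(y)\in\Lambda$ be the element with $\kappa(y)y\in X$.
The definitions give
\begin{equation}\label{eq:inverse}
\alpha\bigl(\beta(\lambda,y),\kappa(y)y\bigr)
=\kappa(\lambda\cdot y)\,\lambda\,\kappa(y)^{-1}.
\end{equation}
For a uniform coupling, there is therefore a constant $C$ such that
\begin{equation}\label{eq:lower}
|\lambda|\leq C|\beta(\lambda,y)|+|\kappa(y)|+|\kappa(\lambda\cdot y)|
\end{equation}
for all $\lambda$ and almost every $y$. Part (a) of the next lemma adapts
Bowen's proof that growth is invariant under integrable measure equivalence
\cite[Appendix~B]{Austin}.

\begin{lemma}\label{lem:growth}
Consider a coupling of finitely generated groups $G=G_0\times\Z^k$ and $\Lambda$
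for which $\beta=(\beta_0,\beta_1)$ is integrable. Put
$L_i(\lambda)=\int_Y|\beta_i(\lambda,y)|\,d\mu(y)$, and let $\Gamma$ be a direct
factor of $\Lambda$ on which $L_0$ is sublinear.
\begin{enumerate}[\upshape(a)]
\item The group $\Gamma$ has subexponential growth.
\item If the coupling is uniform and $k=0$, then $\Gamma$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $R$ with $\mu\{y:|\kappa(y)|>R\}\leq1/8$. Let $Y_\lambda$ be the set of
$y\in Y$ such that
\[
|\beta_0(\lambda,y)|\leq8L_0(\lambda),\quad
|\beta_1(\lambda,y)|\leq8L_1(\lambda),\quad
|\kappa(y)|\leq R,\quad|\kappa(\lambda\cdot y)|\leq R.
\]
By Markov's inequality, $\mu(Y_\lambda)\geq1/2$.

(a) For fixed $y$, equation~\eqref{eq:inverse} shows that $\lambda$ is
determined by the pair $(\beta(\lambda,y),\kappa(\lambda\cdot y))$. On the ball
$B_n$ of radius $n$ in $\Gamma$, we have $L_0=o(n)$ and, by subadditivity,
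$L_1=O(n)$. So each $y$ lies in at most $e^{o(n)}O(n^k)$ of the sets $Y_\lambda$
with $\lambda\in B_n$, uniformly in $y$. Integrating over $Y$ gives
$\#B_n\leq e^{o(n)}$.

(b) Applying \eqref{eq:lower} at a point of $Y_\lambda$ gives
$|\lambda|\leq8CL_0(\lambda)+2R$. If $\Gamma$ were infinite, this would
contradict sublinearity.
\end{proof}

\section{From positive speed to permanent crossings}

In this section, $(Z,m)$ is a measure space and $E\subseteq Z$ is measurable. We
call a transformation $\theta$ of $Z$ \emph{admissible} if it is invertible and
measure-preserving, and $m(\theta^{-1}E\sd E)<\infty$. For such $\theta$, put
\[
D^+(\theta)=\{z:\theta^nz\in E\text{ and }\theta^{-n}z\notin E
\text{ for all large }n\},
\qquad D^-(\theta)=D^+(\theta^{-1}).
\]
If $W$ is wandering for $\theta$ and $m(L)<\infty$, then
\begin{equation}\label{eq:wandering}
\int_W\sum_{n\in\Z}\one_L(\theta^nz)\,dm(z)
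=m\Bigl(L\cap\bigcup_n\theta^nW\Bigr)<\infty.
\end{equation}
Thus almost every orbit through $W$ visits $L$ only finitely often.

\subsection{A single transformation}

Part (d) below is a variant of the Kesten--Spitzer--Whitman argument for the
range of a random walk \cite[Section~4]{Spitzer}.

\begin{lemma}\label{lem:one}
Let $\theta$ be admissible.
\begin{enumerate}[\upshape(a)]
\item The sets $D^\pm(\theta)$ have $\theta$-fundamental domains of finite
measure.
\item They are invariant, up to null sets, under every admissible transformation
that commutes with $\theta$.
\item For almost every $z\notin D^-(\theta)$ such that $\theta^nz\notin E$ for
all large $n$, the orbit of $z$ visits $E$ only finitely often.
\item If $D^+(\theta)$ and $D^-(\theta)$ are null, then
$m(\theta^{-n}E\sd E)=o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $K=\theta^{-1}E\sd E$. It suffices to prove (a) and (b) for $D^+(\theta)$.

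(a) The points $z\in D^+(\theta)$ with $z\notin E$ and $\theta^nz\in E$ for all
$n\geq1$ form a fundamental domain contained in $K$.

(b) Let $\lambda$ be such a transformation. Apply \eqref{eq:wandering} to the
fundamental domain from (a) and to $L=\lambda^{-1}E\sd E$. For almost every
$z\in D^+(\theta)$, we get $\one_E(\theta^n\lambda z)=\one_E(\theta^nz)$ for all
but finitely many $n$, so $\lambda z\in D^+(\theta)$. The same applies to
$\lambda^{-1}$.

(c) The orbit of $z$ either avoids $K$ or has a last visit to $K$. The set of
last visits is wandering, so almost every such orbit visits $K$ finitely often.
Then $\one_E(\theta^{-n}z)$ is constant for large $n$. This constant is $0$,
because $z\notin D^-(\theta)$.

(d) Let $K_0$ be the wandering set of points $w\in K$ with
$\theta^{-j}w\notin K$ for all $j\geq1$. Put
\begin{align*}
a_k&=m\{w\in K\setminus K_0:\theta^{-j}w\notin K\text{ for }1\leq j\leq k\},\\
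b_k&=m\{w\in K_0:\one_E(\theta^kw)\neq\one_E(w)\}.
\end{align*}
The sets defining $a_k$ decrease to the empty set, so $a_k\to0$. For $w\in K_0$,
we have $\one_E(\theta^{-j}w)=\one_E(w)$ for all $j\geq0$. By
\eqref{eq:wandering}, the sequence $\one_E(\theta^kw)$ is eventually constant for
almost every such $w$. Since $D^\pm(\theta)$ are null, the constant is
$\one_E(w)$. Hence $b_k\to0$.

If $z\in\theta^{-n}E\sd E$, there is a least $k\in\{0,\ldots,n-1\}$ such that
$w=\theta^kz$ lies in $K$. Then $\one_E(w)=\one_E(z)$, and $w$ belongs to the
set defining $a_k$ or to the set defining $b_{n-k}$. Therefore
\[
m(\theta^{-n}E\sd E)\leq\sum_{k=0}^{n-1}(a_k+b_{n-k})=o(n).\qedhere
\]
\end{proof}

\subsection{Two commuting transformations}

\begin{lemma}\label{lem:two}
Let $\theta_1$ and $\theta_2$ be commuting admissible transformations. Almost
every $z\in D^+(\theta_1)$ that satisfies
\begin{equation}\label{eq:columns}
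\text{for each }i\in\Z,\qquad
\theta_1^i\theta_2^jz\notin E\text{ for all large }j
\end{equation}
belongs to $D^-(\theta_2)$.
\end{lemma}

\begin{proof}
Let $B$ be the set of points of $D^+(\theta_1)\setminus D^-(\theta_2)$ that
satisfy \eqref{eq:columns}. By Lemma~\ref{lem:one}(b) and (c), we may assume
that $B$ is invariant under both transformations and that every $\theta_2$-orbit
in $B$ visits $E$ finitely often.

For $z\in B$, put $t(z)=\max\{i:\theta_1^iz\notin E\}$, so that
$t(\theta_1z)=t(z)-1$. If $t(\theta_2^jz)<i$, then $\theta_2^j\theta_1^iz\in E$.
For fixed $z$ and $i$, this happens for only finitely many $j$. Hence
$t(\theta_2^jz)\to\infty$ as $|j|\to\infty$, and the function
$j\mapsto t(\theta_2^jz)$ has a largest minimiser. Let $B_0$ be the set of
$z\in B$ for which this minimiser is $0$. Then $B_0$ is $\theta_1$-invariant,
and the sets $\theta_2^jB_0$, for $j\in\Z$, partition $B$.

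The quotient $B/\theta_1$, identified with a fundamental domain, has finite
measure by Lemma~\ref{lem:one}(a). Any two fundamental domains of an invariant
set have the same measure, so $\theta_2$ preserves the measure on $B/\theta_1$.
The infinitely many disjoint sets $\theta_2^jB_0/\theta_1$ therefore have equal
measure. They must be null, and so is $B$.
\end{proof}

\section{Sublinear factors and the proofs of the main theorems}

In Subsections~\ref{subsec:invariant}--\ref{subsec:sublinear}, we fix an ergodic
coupling of finitely generated groups $G=F\times H$ and $\Lambda$ with integrable
cocycle $\beta$. The group $G$ acts on $\cP$ through $F$, and $\beta_F$ denotes
the $F$-component of $\beta$. Give $M=Y\times\cP$ the product $m$ of $\mu$ and
counting measure, and let $\Lambda$ act on $M$ by
\[
\lambda(y,\varphi)=(\lambda\cdot y,\beta_F(\lambda,y)\varphi).
\]
This action preserves $m$. Put $M_S=Y\times S$ and
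\begin{equation}\label{eq:length}
\ell(\lambda)=m(\lambda^{-1}M_S\sd M_S)
=\int_Y\|\beta_F(\lambda,y)\|\,d\mu(y).
\end{equation}
The function $\ell$ is subadditive, and it is finite by Lemma~\ref{lem:metric}.

\subsection{Invariant families of charts}\label{subsec:invariant}

Call a measurable function $q\colon M\to[0,1]$ \emph{thin} if
\[
\sum_{\varphi:\,\im\varphi=J}q(y,\varphi)\leq1
\]
for almost every $y$ and every interval $J$. Thinness is preserved by
translation under $\Lambda$, by convex combinations and by passing to smaller
functions. By Fatou's lemma, it is also preserved by pointwise lower limits.

\begin{lemma}\label{lem:invariant}
The action of $\Lambda$ on $M$ has the following properties.
\begin{enumerate}[\upshape(a)]
\item Every invariant thin function vanishes almost everywhere.
\item If $\cH_1,\cH_2\subseteq M$ are invariant and not null, then for almost
every $y$ there are incompatible charts $\varphi,\psi$ with
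$(y,\varphi)\in\cH_1$ and $(y,\psi)\in\cH_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
A $\Lambda$-invariant function $q$ on $M$ extends to $\Omega\times\cP$ by
$q(gy,g\varphi)=q(y,\varphi)$ for $g\in G$. The extension satisfies
$q(\lambda\omega,\varphi)=q(\omega,\varphi)$. Its restriction to $X\times\cP$ is
therefore invariant under $g(x,\varphi)=(g\cdot x,g\varphi)$. The same applies
to invariant sets. Thinness and compatibility are unaffected by translation
under $G$, so we may work over $X$, where $F$ preserves a finite measure.

(a) Let $\varphi$ be a chart, and choose $h\in F\setminus\{1\}$ supported in its
image. The charts $h^n\varphi$, for $n\in\Z$, are distinct and have the same
image. The integrals $\int_Xq(x,h^n\varphi)\,d\mu(x)$ are all equal, and their
sum is at most $\mu(X)$. Hence they vanish.

(b) By ergodicity, the fibres $\cH_1(x)$ and $\cH_2(x)$ are nonempty for almost
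every $x\in X$. Let $U(x)$ be the union of the interiors of the images of the
charts in $\cH_1(x)$. Then $U(g\cdot x)=gU(x)$. For a nondegenerate closed
interval $J$ with dyadic endpoints in $(0,1)$, put $X_J=\{x:J\subseteq U(x)\}$.
By transitivity, all the sets $X_J$ have the same measure. Moreover,
$X_{J'}\subseteq X_J$ when $J\subseteq J'$, and any two such intervals lie in a
third. So the sets $X_J$ agree up to null sets. Their union is conull, and thus
$U(x)=(0,1)$ almost everywhere.

For almost every $x$, we can therefore find $\varphi\in\cH_1(x)$ and
$\psi\in\cH_2(x)$ whose images have a common interior point. For each of the
countably many pairs $(\varphi,\psi)$ with overlapping images, fix
$h\in F\setminus\{1\}$ supported in $\im\varphi\cap\im\psi$. Apply Poincar\'e
recurrence to $h^{-1}$ and the set $\{x:\varphi\in\cH_1(x)\}$. For almost every
$x$ in this set, there is $n\geq1$ with $h^n\varphi\in\cH_1(x)$. By
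Lemma~\ref{lem:compatible}(b), one of $\varphi$ and $h^n\varphi$ is incompatible
with $\psi$.
\end{proof}

\subsection{Stationary paths}

Let $\Gamma\leq\Lambda$ have a finite symmetric generating set $\Sigma$
containing $1$, and let $\sigma$ be the left shift on $\Xi=\Sigma^{\Z}$. A point
$\xi=(s_j)_{j\in\Z}$ defines a path in $\Gamma$ by $\xi_0=1$ and
$\xi_{n+1}=s_n\xi_n$ for $n\in\Z$. For a shift-invariant probability measure
$\nu$ on $\Xi$, consider
\[
\theta\colon\Xi\times M\to\Xi\times M,\qquad
\theta(\xi,u)=(\sigma\xi,s_0u),\qquad E=\Xi\times M_S.
\]
Then $\theta^n(\xi,u)=(\sigma^n\xi,\xi_nu)$ and
\begin{equation}\label{eq:speed}
(\nu\otimes m)(\theta^{-n}E\sd E)=\int_\Xi\ell(\xi_n)\,d\nu(\xi).
\end{equation}
In particular, $\theta$ is admissible.

\begin{lemma}\label{lem:path}
If $\ell$ is not sublinear on $\Gamma$, then $\nu$ can be chosen so that
$D^+(\theta)$ is not null.
\end{lemma}

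\begin{proof}
There are $c>0$ and arbitrarily large $n$ for which some word of length $n$ over
$\Sigma$ represents an element $\gamma$ with $\ell(\gamma)\geq cn$. Extend this
word to an $n$-periodic point $\zeta\in\Xi$ with $\zeta_n=\gamma$, and put
$\nu_n=\frac1n\sum_{j=0}^{n-1}\delta_{\sigma^j\zeta}$.

Fix $k\geq1$ and put $A=\max_{s\in\Sigma}\ell(s)$. For $0\leq r<k$, cut the word
at the positions congruent to $r$ modulo $k$. Subadditivity gives
\[
\ell(\gamma)\leq2kA+\sum_{\substack{0\leq j<n\\ j\equiv r\ (\mathrm{mod}\ k)}}
\ell\bigl((\sigma^j\zeta)_k\bigr).
\]
Summing over $r$ yields $kcn\leq2k^2A+n\int\ell(\xi_k)\,d\nu_n(\xi)$. Any weak*
limit point $\nu$ of the measures $\nu_n$ is thus shift-invariant and satisfies
$\int\ell(\xi_k)\,d\nu(\xi)\geq ck$ for every $k$.

By \eqref{eq:speed} and Lemma~\ref{lem:one}(d), one of $D^\pm(\theta)$ is not
null. The map $(s_j)_j\mapsto(s_{-j-1}^{-1})_j$ replaces the path $(\xi_n)$ by
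$(\xi_{-n})$ and exchanges these two sets. Pushing $\nu$ forward by this map if
necessary completes the proof.
\end{proof}

\subsection{One factor is sublinear}\label{subsec:sublinear}

\begin{proposition}\label{prop:main}
If $\Lambda=\Lambda_1\times\Lambda_2$, then $\ell$ is sublinear on at least one
of the two factors.
\end{proposition}

\begin{proof}
Suppose not. Lemma~\ref{lem:path} gives $(\Xi_i,\nu_i)$ and $\theta_i$ for each
$\Lambda_i$, with $D_i^+\coloneqq D^+(\theta_i)$ not null. Write
$D_i^-=D^-(\theta_i)$. The other factor $\Lambda_{3-i}$ acts on $\Xi_i\times M$
through the second coordinate, by admissible transformations that commute with
$\theta_i$. By Lemma~\ref{lem:one}(b), we may assume that it preserves $D_i^+$
and $D_i^-$. Define
\[
p_i(u)=\nu_i\{\xi:(\xi,u)\in D_i^+\}\qquad(u\in M).
\]
This function is $\Lambda_{3-i}$-invariant and not almost everywhere zero.

If $(\xi,y,\varphi)$ and $(\xi,y,\varphi')$ lie in $D_i^+$, then $\varphi$ and
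$\varphi'$ both lie in $\beta_F(\xi_n,y)^{-1}S$ for large $n$, so they are
compatible. By Lemma~\ref{lem:compatible}(a), distinct charts with the same
image therefore give disjoint events in $\Xi_i$. Thus $p_i$ is thin.

\emph{Step 1: an incompatible pair.}
Apply Lemma~\ref{lem:invariant}(b) to the $\Lambda$-invariant sets
$\cH_i=\Lambda_i\{p_i>0\}$. By countability, there are incompatible charts
$\varphi_0,\psi_0$, elements $\lambda_i\in\Lambda_i$ and $g\in F$, and a set of
points $y$ of positive measure on which
\[
p_1(\lambda_1(y,\varphi_0))>0,\qquad
p_2(\lambda_2(y,\psi_0))>0,\qquad
\beta_F(\lambda_1\lambda_2,y)=g.
\]
The charts $\varphi=g\varphi_0$ and $\psi=g\psi_0$ are incompatible. Translating
by $\lambda_1\lambda_2$ and using the invariance of $p_1$ and $p_2$, we obtain
\begin{equation}\label{eq:pair}
\int_Yp_1(y,\varphi)\,p_2(y,\psi)\,d\mu(y)>0.
\end{equation}

\emph{Step 2: the function $p_1$ does not vanish on $D_2^-$.}
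Extend $\theta_1$ and $\theta_2$ to $Z=\Xi_1\times\Xi_2\times M$, each acting
trivially on the other path coordinate. The extensions commute, and they are
admissible for $E=\Xi_1\times\Xi_2\times M_S$. By \eqref{eq:pair}, the triples
$(\xi,\eta,y)$ with
\[
(\xi,y,\varphi)\in D_1^+\quad\text{and}\quad(\eta,y,\psi)\in D_2^+
\]
form a set of positive measure. For such a triple, put
$z=(\xi,\eta,y,\varphi)$ and fix $i\in\Z$. Since $D_2^+$ is
$\Lambda_1$-invariant, it contains $(\eta,\xi_i(y,\psi))$. Hence
$\beta_F(\eta_j\xi_i,y)\psi\in S$ for all large $j$. For these $j$,
incompatibility forces $\beta_F(\eta_j\xi_i,y)\varphi\notin S$, that is,
$\theta_1^i\theta_2^jz\notin E$.

Lemma~\ref{lem:two} now shows that $(\eta,y,\varphi)\in D_2^-$ for almost all
these triples. Consequently, the function $(\eta,u)\mapsto p_1(u)$ is not almost
everywhere zero on $D_2^-$.

\emph{Step 3: averaging.}
The quotient $Q=D_2^-/\theta_2$ has finite measure by Lemma~\ref{lem:one}(a),
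and $\Lambda_1$ acts on it preserving the measure. Being $\Lambda_2$-invariant,
$p_1$ descends to a bounded function on $Q$, whose integral is positive by
Step~2. Let $\bar p$ be the element of least norm in the closed convex hull of
its $\Lambda_1$-orbit in $L^2(Q)$. Then $\bar p$ is $\Lambda_1$-invariant and
has the same positive integral.

Choose finite convex combinations $q_n$ of the functions $p_1\circ\lambda$, for
$\lambda\in\Lambda_1$, that converge to $\bar p$ almost everywhere on $Q$. Each
$q_n$ is a thin $\Lambda_2$-invariant function on $M$. Hence
\[
q(u)=\inf_{\lambda\in\Lambda_1}\,\liminf_{n\to\infty}q_n(\lambda u)
\qquad(u\in M)
\]
is thin and invariant under both factors. Since $D_2^-$ and $\bar p$ are
$\Lambda_1$-invariant, we have $q(u)=\bar p(\eta,u)$ for almost every
$(\eta,u)\in D_2^-$. So $q$ is not almost everywhere zero, which contradicts
Lemma~\ref{lem:invariant}(a).
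\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorems~\ref{thm:uniform} and~\ref{thm:integrable}]
Take an ergodic coupling of $G=F$ and $\Lambda_1\times\Lambda_2$ with $\beta$
integrable. By Proposition~\ref{prop:main} and Lemma~\ref{lem:metric}, the
function $\lambda\mapsto\int_Y|\beta(\lambda,y)|\,d\mu(y)$ is sublinear on one of
the factors. By Lemma~\ref{lem:growth}, that factor has subexponential growth,
and it is finite if the coupling is uniform.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:classification}]
Only the forward implication needs proof. Take an ergodic uniform coupling of
$G=F^a\times\Z^k$ and $\Lambda=F^b\times\Z^d$. Write $\beta=(\beta_0,\beta_1)$,
with values in $F^a$ and $\Z^k$ respectively. Let $\ell_1,\ldots,\ell_a$ be the
functions \eqref{eq:length} for the $a$ copies of $F$ in $G$.

Since $F$ has exponential growth, Lemmas~\ref{lem:metric}
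and~\ref{lem:growth}(a) show that on each of the $b$ copies of $F$ in $\Lambda$,
some $\ell_r$ is not sublinear. By Proposition~\ref{prop:main}, this $\ell_r$ is
sublinear on the product of all the other factors of $\Lambda$. Distinct copies
of $F$ thus give distinct indices $r$, so $b\leq a$. By symmetry, $a=b$. Every
index therefore occurs, and all the functions $\ell_r$ are sublinear on $\Z^d$.
In particular,
\begin{equation}\label{eq:zero}
n^{-1}|\beta_0(nv,\cdot)|\longrightarrow0\quad\text{in }L^1(Y)
\qquad(v\in\Z^d).
\end{equation}

By the mean ergodic theorem, $n^{-1}\beta_1(nv,\cdot)$ converges in
$L^1(Y;\R^k)$ to a function $y\mapsto A_y(v)$. For $w\in\Z^d$, the difference
\[
\beta_1(nv,w\cdot y)-\beta_1(nv,y)=\beta_1(w,(nv)\cdot y)-\beta_1(w,y)
\]
is bounded independently of $n$. Hence $y\mapsto A_y(v)$ is $\Z^d$-invariant.
The identity $\beta_1(n(v+w),y)=\beta_1(nv,(nw)\cdot y)+\beta_1(nw,y)$ then
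gives $A_y(v+w)=A_y(v)+A_y(w)$ almost everywhere.

Now put $\lambda=nv$ in \eqref{eq:lower} and divide by $n$. The terms involving
$\kappa$ tend to zero in measure, so \eqref{eq:zero} yields $|v|\leq C|A_y(v)|$
for all $v\in\Z^d$ and almost every $y$. For such $y$, the linear extension
$A_y\colon\R^d\to\R^k$ satisfies the same inequality by homogeneity and density,
so it is injective. Thus $d\leq k$, and symmetry gives $d=k$.
\end{proof}

\begin{remark}\label{rem:limits}
For an arbitrary topological coupling of $F$ with $\Lambda_1\times\Lambda_2$,
two commuting path transformations still preserve some measure, since $\Z^2$ is
amenable. Lemma~\ref{lem:invariant}, however, needs a finite measure on $X$ that
is invariant under $F$, and a quasi-isometry need not provide one.
Theorem~\ref{thm:uniform} shows that if $F$ and $F\times\Z$ are quasi-isometric,
then none of their topological couplings carries a nonzero invariant Radon
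measure. We do not know whether such a coupling exists.
\end{remark}

\end{document}
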